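\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\So}{\mathcal{S}^1}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HD}{\mathcal{H}_{DW}}
\newcommand{\ini}{{\scriptscriptstyle in}}
\newcommand{\jp}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{On Relaxation and Recurrence in the De Gregorio Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Smooth solutions of the De Gregorio model on the circle are expected to relax, generically, to ground states $m+A\sin(\theta-\theta_0)$. We prove two results on this question. The first decides the fate of every solution that starts $C^2$-close to a ground state, with no restriction on the mean $m$. Apart from the ground states themselves, such a solution relaxes if and only if its vorticity vanishes somewhere. The estimates prove the conjecture of Lei, Liu and Ren that all shifted ground states are exponentially stable. They also cover the degenerate state $1-\cos\theta$, near which part of the conserved energy concentrates at a point. The second result is that the Gaussian free field is invariant under the evolution of the square root of the vorticity. This gives almost sure global well-posedness half a derivative below the energy space, and almost every solution is recurrent. The main tools for the first result are a projective change of variable, an explicit orthogonal basis and a localized virial inequality.
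\end{abstract}

\section{Introduction}

The Constantin-Lax-Majda equation $\partial_t\omega=\omega H\omega$ \cite{CLM} models vortex stretching in the 3D Euler equations, and its solutions can blow up. De Gregorio \cite{DG} added convection and obtained
\begin{equation}\label{DG}
\partial_t\omega+u\partial_\theta\omega=\omega\partial_\theta u,\qquad \partial_\theta u=H\omega .
\end{equation}
We work on $\So=\R/2\pi\Z$, where the Hilbert transform $H$ has symbol $-i\operatorname{sgn}k$, and we write $\Lambda=H\partial_\theta$. The velocity is fixed by a gauge such as $\int u\,d\theta=0$ or $u(t,\theta_0)=0$. A change of gauge amounts to a time-dependent rotation. The mean of $\omega$ is conserved. We call the elements of
$$\G=\operatorname{span}\{1,\cos\theta,\sin\theta\}$$
\emph{ground states}. Each of them is stationary in a suitable gauge.

Equation \eqref{DG} admits blow-up from smooth data on the line \cite{CHH}, and from H\"older data on the line and on the circle \cite{EJ,Chen}. For smooth data on the circle, simulations show no blow-up \cite{OSW}, and Jia, Stewart and \v Sver\'ak \cite{JSS} observed that generic solutions approach a ground state in $H^s$ for $s<\frac32$. They proved this for mean zero data that are $C^2$-close to $-\sin\theta$. Lei, Liu and Ren \cite{LLR} found an energy proof in the space
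$$\HD=\Big\{\eta\in H^1(\So)\ \Big|\ \eta(0)=0,\ \ \|\eta\|_{\HD}^2=\frac1{4\pi}\int_{-\pi}^{\pi}\frac{|\partial_\theta\eta|^2}{\sin^2\frac\theta2}\,d\theta<\infty\Big\}.$$
Their proof applies to the shifted ground states $-\sin\theta+\alpha(1-\cos\theta)$ for small $|\alpha|$, and they conjectured exponential stability for all $\alpha\in\R$. They also discovered that $\|\sqrt\omega\|_{H^1}$ is conserved when $\omega\ge0$, so that non-negative data with $\sqrt\omega\in H^1$ have global solutions. The long time behaviour of those solutions was not determined.

Our first theorem describes the dynamics near the whole space $\G$.

\begin{thm}\label{dichotomy}
There is an absolute constant $\delta_0>0$ with the following property. Let $\omega_\ini\in C^2(\So)$ satisfy $\|\omega_\ini-\Omega\|_{C^2}<\delta_0\|\Omega\|_{C^2}$ for some $\Omega\in\G$. Then the solution of \eqref{DG} is global in $H^1$, and the following alternative holds.
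\begin{enumerate}
\item[(i)] Suppose that $\omega_\ini$ vanishes somewhere. Choose a zero $\theta_0$ with $a=-\partial_\theta\omega_\ini(\theta_0)\ge0$, and let $m$ be the mean of $\omega_\ini$. Then $\omega(t)$ is bounded in $H^{3/2}$ and, in the gauge $u(t,\theta_0)=0$,
$$\omega(t)\to-a\sin(\theta-\theta_0)+m\big(1-\cos(\theta-\theta_0)\big)\quad\text{in } H^s\text{ as }t\to\infty$$
for every $s<\frac32$. The convergence is exponential if $a>0$.
\item[(ii)] Suppose that $\omega_\ini$ has no zero and $\omega_\ini\notin\G$. Then $\inf_{t\in\R}\operatorname{dist}_{H^1}(\omega(t),\G)>0$.
\end{enumerate}
\end{thm}

Part (ii) follows from conservation laws and needs no smallness. The substance of the theorem is part (i), where $\delta_0$ does not shrink as the two zeros of $\Omega$ merge. The limiting case $a=0$ concerns non-negative vorticity, and shows that the global solutions of \cite{LLR} can create small scales.

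\begin{cor}\label{growth}
In Theorem \ref{dichotomy}, suppose that $\omega_\ini\ge0$ has a zero and $\omega_\ini\notin\G$. Then the limit $\omega_\infty$ satisfies $\|\sqrt{\omega_\infty}\|_{H^1}<\|\sqrt{\omega_\ini}\|_{H^1}$, and $\|\partial_\theta^2\omega(t)\|_{L^\infty}\to\infty$ as $t\to\infty$.
\end{cor}

Up to rotation, the ground states that vanish somewhere are
$$\Omega_{a,m}=-a\sin\theta+m(1-\cos\theta),\qquad a\ge0,\quad m\in\R .$$
We deduce part (i) from the following estimate, which is uniform over this family.

\begin{thm}\label{stability}
There are absolute constants $\delta,C>0$ with the following property. Let $a\ge0$, $m\in\R$ and $\lambda=a+|m|>0$. Suppose that $\eta_\ini\in\HD$ has mean zero and
\begin{equation}\label{small}
\|\eta_\ini\|_{\HD}\le\delta\lambda,\qquad |\eta_\ini(\theta)|\le\delta\big(\lambda\theta^2+a|\theta|\big)\quad\text{for }|\theta|\le\pi .
\end{equation}
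Then \eqref{DG}, in the gauge $u(t,0)=0$, has a global $H^1$ solution $\omega=\Omega_{a,m}+\eta$ with $\eta(0)=\eta_\ini$. For $t\geq0$ it satisfies
\begin{equation}\label{decay}
\|\eta(t)\|_{\HD}\le Ce^{-at/5}\|\eta_\ini\|_{\HD},\qquad \lambda\int_0^\infty\|\eta(t)\|_{H^1}^2\,dt\le C\|\eta_\ini\|_{\HD}^2 .
\end{equation}
Moreover $\|\eta(t)\|_{H^1}\to0$ as $t\to\infty$, also when $a=0$.
\end{thm}

The case $a=1$ gives the conjecture stated at the end of Section 3 of \cite{LLR}. The rate does not depend on $\alpha$, and the admissible perturbations grow with $|\alpha|$.

\begin{cor}\label{conj}
There is an absolute constant $\delta_1>0$ such that the following holds for every $\alpha\in\R$. If $\omega_\ini=\Omega_{1,\alpha}+\zeta_\ini$ with $\|\zeta_\ini\|_{\HD}\le\delta_1\sqrt{1+|\alpha|}$, and $m$ is the mean of $\omega_\ini$, then in the gauge $u(t,0)=0$
$$\|\omega(t)-\Omega_{1,m}\|_{\HD}\le Ce^{-t/5}\|\zeta_\ini\|_{\HD},\qquad t\geq0 .$$
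\end{cor}

The proof of Theorem \ref{stability} rests on three observations. First, in the variable $\xi=-\cot\frac\theta2$ the vector field $\Omega_{a,m}\partial_\theta$ becomes $(a\xi+m)\partial_\xi$. The $\dot H^1$ norm in this variable is equivalent to the $\HD$ norm, and the part of the linearized operator that contains $m$ is exactly skew for it. Second, the matrix bound that gives damping at a rate proportional to $a$ also gives a virial inequality. This yields local decay at a rate proportional to $|m|$, which survives at $a=0$. Third, the only nonlinear term that local decay does not control is a dilation. We remove it by modulation, and we bound the modulation parameter by following one particle.

The use of a basis of differences of Fourier modes is modelled on \cite{LLR}, although our basis and inner product are different. The $H^{3/2}$ bound uses a quadratic form found in \cite{JSS}. Localized virial inequalities are familiar from the stability theory of solitons, see \cite{MM}.

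Our second result goes in the opposite direction. Following \cite{LLR}, write $\omega=|f|^2$, where $f$ solves
\begin{equation}\label{eqf}
\partial_tf+u\partial_\theta f=\tfrac12f\partial_\theta u,\qquad \partial_\theta u=H(|f|^2),\qquad \int_{\So}u\,d\theta=0 .
\end{equation}
We allow $f$ to take values in $\R^d$, $d\ge1$. The Gibbs measure of the conserved quantity $\|f\|_{H^1}^2$ is the law $\rho$ of the Gaussian free field
$$f=\sum_{k\in\Z}\frac{g_k}{\sqrt{1+k^2}}\,e^{ik\theta}.$$
Here $g_0\in\R^d$ and $g_k\in\mathbb C^d$, $k\ge1$, are independent standard Gaussian vectors, and $g_{-k}=\overline{g_k}$. This measure has full support in the Fr\'echet space $\mathcal C=\bigcap_{\gamma<1/2}C^\gamma(\So;\R^d)$, and it gives zero mass to $H^{1/2}$.

\begin{thm}\label{gibbs}
For $\rho$-almost every $f_\ini$, equation \eqref{eqf} has a unique distributional solution $f\in C(\R;\mathcal C)$ with $f(0)=f_\ini$. The flow preserves $\rho$. Almost surely, $\|f(t)\|_{C^\gamma}=O(|t|^\epsilon)$ as $|t|\to\infty$ for all $\gamma<\frac12$ and $\epsilon>0$, and there are times $t_n\to\infty$ with $f(t_n)\to f_\ini$ in $\mathcal C$. In particular, the solution $\omega=|f|^2$ of \eqref{DG} almost surely does not approach $\G$, even in the sense of distributions.
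\end{thm}

\begin{rem}
Theorem \ref{dichotomy}(i) is a local result. We do not prove the conjecture of \cite{JSS} for generic sign-changing data far from $\G$. Section 2 shows that, once non-zero means are allowed, that conjecture must be restricted to data that vanish somewhere.
\end{rem}

Among other recent works, \cite{Chen,HQS} treat global regularity for odd data with a sign condition, and \cite{GJ,PC} treat the instability of the excited states $\sin k\theta$. Invariant measures for a viscous, randomly forced relative of \eqref{DG} are constructed in \cite{FFS}.

Section 2 deals with vorticity without zeros. In Section 3 we prove Theorem \ref{stability} and deduce Theorem \ref{dichotomy} and the two corollaries. Theorem \ref{gibbs} is proved in Section 4, using a uniqueness lemma from the Appendix.

We use the standard $H^1$ theory of \eqref{DG}, see \cite{OSW}. (A non-zero mean $m$ only adds the skew-adjoint term $mH\omega$ to the mean zero equation.) The equation is locally well-posed in $H^1$. A solution continues, and keeps any higher regularity, as long as its $H^1$ norm is bounded. One has $|\frac{d}{dt}\|\omega\|_{H^1}^2|\lesssim\|\omega\|_{H^1}^3$, and solutions bounded in $H^1$ depend continuously in $L^2$ on their data. The equation is invariant under
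\begin{equation}\label{sym}
\omega\mapsto-\omega(t,-\theta),\qquad \omega\mapsto c\,\omega(ct,\theta)\quad(c\neq0).
\end{equation}

\section{Absence of Relaxation for Non-vanishing Vorticity}

\begin{prop}\label{nozero}
If $\omega_\ini\in H^1\setminus\G$ has no zero, then the solution of \eqref{DG} is global and $\inf_{t\in\R}\operatorname{dist}_{H^1}(\omega(t),\G)>0$.
\end{prop}

\begin{proof}
By \eqref{sym} we may assume $\omega_\ini>0$. By \cite[Theorem 1.1]{LLR} the solution is global, and $\int\omega$ and $E=\int(\partial_\theta\sqrt\omega)^2$ are conserved. Positivity is preserved along characteristics. The quantity $\ell=\int\omega^{-1}$ is conserved because $\partial_t\omega^{-1}+\partial_\theta(u\omega^{-1})=0$. Since $\int|\partial_\theta\log\omega|\le2\sqrt{E\ell}$, the solution is bounded above and below by positive constants for all time. Hence it is also bounded in $H^1$.

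Consider the conserved quantity $\Delta(\omega)=E-\frac14\int\omega+\pi^2/\ell$. It is the deficit in a known inequality of Blaschke-Santal\'o type, which can be seen as follows. The function
$$\Phi(\theta)=\sqrt{\omega(\theta)}\,\exp\Big(\frac{i\pi}{\ell}\int_0^\theta\omega^{-1}\Big)$$
satisfies $\Phi(\theta+2\pi)=-\Phi(\theta)$, and
$$\Delta(\omega)=\int_0^{2\pi}\Big(|\partial_\theta\Phi|^2-\frac14|\Phi|^2\Big)d\theta=2\pi\sum_{k\in\Z+\frac12}\Big(k^2-\frac14\Big)|\Phi_k|^2 .$$
If this vanishes, then $\omega=|\Phi|^2\in\G$. So $\Delta(\omega_\ini)>0$.

For a positive ground state $m+A\sin(\theta-\theta_0)$, put $s=\sqrt{m^2-A^2}$. Then $\ell=2\pi/s$ and $E=\frac\pi2(m-s)$, so $\Delta=0$. If the infimum in the proposition were zero, a sequence $\omega(t_n)$ would converge in $H^1$ to a positive ground state. This would give $\Delta(\omega_\ini)=\Delta(\omega(t_n))\to0$, a contradiction.
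\end{proof}

\section{Stability of the Ground States with a Zero}

In this section all implicit constants are absolute, and $\jp\xi=\sqrt{1+\xi^2}$.

\subsection{Linearized equation at $\omega=\Omega_{a,m}$}

Call a smooth real function $\eta$ on $\So$ \emph{admissible} if it has mean zero and $\eta(0)=\partial_\theta\eta(0)=0$. Write $\Omega=\Omega_{a,m}$ and
$$\omega=\Omega+\eta,\qquad u=-\Omega+v,\qquad \partial_\theta v=H\eta,\quad v(t,0)=0 .$$
Then \eqref{DG} becomes
\begin{equation}\label{pert}
\partial_t\eta=L\eta+\eta\partial_\theta v-v\partial_\theta\eta,\qquad L\eta=\Omega\,\partial_\theta\zeta-\zeta\,\partial_\theta\Omega,\qquad \zeta=\eta+v .
\end{equation}
Admissibility is preserved. Indeed, the zero at $\theta=0$ persists, and $(\partial_t+u\partial_\theta)\partial_\theta\omega=\omega\partial_\theta^2u$ shows that the slope there is constant.

Let $\xi=-\cot\frac\theta2\in\R$, so that $\partial_\xi=(1-\cos\theta)\partial_\theta$. In this variable a vector field $F\partial_\theta$ has the component $F/(1-\cos\theta)$, whose $\xi$-derivative is
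$$\mathcal PF=\partial_\theta F-F\cot\tfrac\theta2 .$$
The components of $1-\cos\theta$ and $\sin\theta$ are $1$ and $-\xi$. For admissible $\eta$ we define
\begin{equation}\label{vars}
b=H\eta(0),\qquad \varphi=\frac{\eta}{1-\cos\theta},\qquad \psi=\frac{v-b\sin\theta}{1-\cos\theta},\qquad p=\partial_\xi\varphi,\qquad r=\partial_\xi\psi .
\end{equation}
The functions $\varphi$ and $\psi$ are smooth on $\So$. Hence $p,r=O(\jp\xi^{-2})$, and each $\xi$-derivative gains a further power. This justifies the integrations by parts below.

The components of $\omega$ and $u$ are
$$W=a\xi+m+\varphi,\qquad U=-(a+b)\xi-m+\psi .$$
The nonlinearity in \eqref{DG} is a Lie bracket, so it keeps its form in the new variable. Thus
\begin{equation}\label{line}
\partial_tW+U\partial_\xi W=W\partial_\xi U,\qquad\text{and hence}\qquad \partial_tp+U\partial_\xi p=W\partial_\xi r .
\end{equation}
We measure $\eta$ by the two norms $D\le N$ given by
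$$N^2=\int_\R p^2\,d\xi,\qquad D^2=\int_\R\jp\xi^{-3/2}p^2\,d\xi .$$

\begin{lem}\label{key}
For every admissible $\eta$,
$$\int_\R p\,\partial_\xi r\,d\xi=0,\qquad \Big|2\int_\R\xi\,p\,\partial_\xi r\,d\xi\Big|\le\frac{N^2}{\sqrt3}.$$
\end{lem}

\begin{proof}
\emph{Step 1. An orthogonal basis.} Put $z=e^{i\theta}$, $c_k=k(k+1)$ and
$$P_k=i\big(kz^{k+1}-(k+1)z^k+1\big)=i(1-z)\big(1+z+\dots+z^{k-1}-kz^k\big),\qquad k\ge1 .$$
Since $d\xi=2|1-z|^{-2}d\theta$ and $|1-z|^2=-(1-z)^2/z$, we have
$$\int P_k\overline{P_l}\,d\xi=4\pi c_k\delta_{kl},\qquad \int P_kP_l\,d\xi=0 .$$
Let $F=\sum F_jz^j$ be smooth and real with $F(0)=\partial_\theta F(0)=0$, and set $S_k(F)=\sum_{j>k}F_j$. Then $F$ differs from $2\Re\sum_{k\ge1}S_k(F)(z^{k+1}-z^k)$ by a combination of $\sin\theta$ and $1-\cos\theta$, on which $\mathcal P$ is constant. From $\cot\frac\theta2=i\frac{z+1}{z-1}$ we get $\mathcal P(z^{k+1}-z^k)=P_k-i$. Both $\mathcal PF$ and the $P_k$ vanish at $\theta=0$, so $\mathcal PF=2\Re\sum_{k\geq1} S_k(F)P_k$. Therefore, for two such functions,
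\begin{equation}\label{parseval}
\int\mathcal PF\,\mathcal PG\,d\xi=8\pi\Re\sum_{k\ge1}c_k\overline{S_k(F)}\,S_k(G).
\end{equation}

\emph{Step 2. The operator $L$ in this basis.} The function $L\eta$ and its derivative vanish at $\theta=0$, and $\mathcal PL\eta=(a\xi+m)\partial_\xi(p+r)$. Hence
\begin{equation}\label{form1}
\int\mathcal P\eta\,\mathcal PL\eta\,d\xi=-\frac a2N^2+\int(a\xi+m)\,p\,\partial_\xi r\,d\xi .
\end{equation}
We compute the left side again using \eqref{parseval}. For $j\ge1$ we have $\zeta_j=(1-\frac1j)\eta_j$, and for $j\geq2$
\begin{equation}\label{fourierL}
(L\eta)_j=imj\,\zeta_j-\frac{a+im}2(j-2)\zeta_{j-1}+\frac{a-im}2(j+2)\zeta_{j+1}.
\end{equation}
Write $S_k=S_k(\eta)$, $A_k=\frac{(k-1)^2}{k}$ and $B_k=\frac{k(k+2)}{k+1}$. Summing \eqref{fourierL} over $j>k$ gives
$$S_k(L\eta)=a\sum_{j>k}\zeta_j-\frac{a+im}2A_k(S_{k-1}-S_k)-\frac{a-im}2B_k(S_k-S_{k+1}).$$
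Summation by parts gives
$$\sum_{j>k}\zeta_j=\frac{k}{k+1}S_k+\sum_{j>k}\frac{S_j}{c_j}.$$
Now $A_1=0$ and $c_kB_k=c_{k+1}A_{k+1}=k^2(k+2)$. So the terms $A_kS_{k-1}$ and $B_kS_{k+1}$ cancel in $\Re\sum c_k\overline{S_k}S_k(L\eta)$, and $m$ drops out. Since $\frac k{k+1}-\frac12(B_k-A_k)=-\frac12+\frac1{2c_k}$, we obtain
\begin{equation}\label{form2}
\Re\sum_{k\ge1}c_k\overline{S_k}\,S_k(L\eta)=-\frac a2\sum_{k\ge1}c_k|S_k|^2+\frac a2\sum_{j,k\ge1}\frac{\min(c_j,c_k)}{\max(c_j,c_k)}\,S_j\overline{S_k}.
\end{equation}

Let $x_k=\sqrt{8\pi c_k}\,S_k$, so that $\|x\|_{\ell^2}=N$. Let $M$ be the symmetric matrix with $M_{jk}=c_k^{1/2}c_j^{-3/2}$ for $k\le j$. Comparing the coefficients of $m$ and $a$ in \eqref{form1} and \eqref{form2}, we find
$$\int p\,\partial_\xi r\,d\xi=0,\qquad 2\int\xi\,p\,\partial_\xi r\,d\xi=\langle Mx,x\rangle .$$
Finally, $\sum_{k<j}c_k=\frac13(j-1)c_j$, so the Hilbert-Schmidt norm of $M$ is given by
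$$\sum_{j,k}M_{jk}^2=\sum_{j\ge1}\frac{1+\frac23(j-1)}{c_j^2}=\frac13\sum_{j\ge1}\Big(\frac1{j^2}-\frac1{(j+1)^2}\Big)=\frac13 .$$
This proves the lemma.
\end{proof}

\subsection{Weighted estimates and a virial inequality}

\begin{lem}\label{weighted}
For admissible $\eta$ we have $N\simeq\|\eta\|_{\HD}$ and
\begin{gather}
|\varphi(\xi)|\lesssim N\jp\xi^{1/2},\qquad \|\eta\|_{H^1}+|b|\lesssim D,\label{w1}\\
\|\jp\xi^{5/4}\partial_\xi r\|_{L^2(\R)}\lesssim D,\qquad |r(\xi)|\lesssim D\jp\xi^{-3/4},\qquad |\psi(\xi)|\lesssim D\jp\xi^{1/4}.\label{w2}
\end{gather}
\end{lem}

\begin{proof}
For $|\theta|\le\pi$ we have $|\theta|\simeq\jp\xi^{-1}$ and $d\theta=2\jp\xi^{-2}d\xi$. Let $\varphi_0$ be the value of $\varphi$ at $\xi=0$. By Cauchy-Schwarz,
$$|\varphi(\xi)-\varphi_0|\lesssim\min\big(N\jp\xi^{1/2},\,D\jp\xi^{5/4}\big).$$
The mean zero condition reads $\int\varphi\jp\xi^{-4}d\xi=0$. Hence $|\varphi_0|\lesssim D$, and the first bound in \eqref{w1} follows.

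Hardy's inequality now gives $\|\jp\xi^{-1}\varphi\|_{L^2(\R)}\lesssim N$ and $\|\jp\xi^{-7/4}\varphi\|_{L^2(\R)}\lesssim D$. Since $\partial_\theta\eta=p+\varphi\sin\theta$, we get $\|\eta\|_{\HD}\lesssim N$ and
\begin{equation}\label{w3}
\int_{-\pi}^\pi|\partial_\theta\eta|^2\,|\theta|^{-1/2}d\theta\lesssim D^2 .
\end{equation}
This gives the rest of \eqref{w1}. The bound $N\lesssim\|\eta\|_{\HD}$ follows from $p=\mathcal P\eta$ and Hardy's inequality $\|\theta^{-2}\eta\|_{L^2}\lesssim\|\theta^{-1}\partial_\theta\eta\|_{L^2}$.

The Hilbert transform is bounded on $L^2(|\theta|^{-1/2}d\theta)$, because $|\theta|^{-1/2}$ is an $A_2$ weight \cite{HMW}. So $v_1=v-b\sin\theta$ satisfies $\int|\partial_\theta^2v_1|^2|\theta|^{-1/2}d\theta\lesssim D^2$ by \eqref{w3}. Both $v_1$ and $\partial_\theta v_1$ vanish at $\theta=0$, and $r=\mathcal Pv_1$. Applying Hardy's inequality twice, we obtain
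$$\int_\R\jp\xi^{5/2}|\partial_\xi r|^2d\xi\simeq\int_{-\pi}^\pi\frac{|\partial_\theta r|^2}{|\theta|^{1/2}}\,d\theta\lesssim\int_{-\pi}^\pi\Big(|\partial^2_\theta v_1|^2+\frac{|\partial_\theta v_1|^2}{\theta^2}+\frac{v_1^2}{\theta^4}\Big)\frac{d\theta}{|\theta|^{1/2}}\lesssim D^2 .$$
Since $r$ vanishes at $\xi=\pm\infty$, the bound on $r$ follows by Cauchy-Schwarz. The bound on $\psi$ follows by integrating from $\xi=0$, where $|\psi|=\frac12|v_1(\pi)|\lesssim D$.
\end{proof}

Next we replace the unbounded weight $\xi$ in Lemma \ref{key} by a bounded one.

\begin{lem}\label{virial}
There is an absolute constant $R\ge1$ such that $w(\xi)=\int_0^\xi\jp{s/R}^{-3/2}ds$ satisfies, for all admissible $\eta$,
$$-\int w'p^2\,d\xi+2\int w\,p\,\partial_\xi r\,d\xi\le-\frac14D^2 .$$
\end{lem}

\begin{proof}
An admissible $\eta$ is determined by $p$, so we may write $\partial_\xi r=\mathcal Kp$ with $\mathcal K$ linear. Every $p\in C_c^\infty(\R)$ with zero integral comes from an admissible $\eta$, and such functions are dense in $L^2(\R)$. Hence $\mathcal K$ extends to $L^2(\R)$, and by \eqref{w2} and Lemma \ref{key},
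\begin{equation}\label{Kbound}
\|\jp\xi^{5/4}\mathcal Kq\|_{L^2}\lesssim\|\jp\xi^{-3/4}q\|_{L^2},\qquad 2\int\xi\,q\,\mathcal Kq\,d\xi\le\frac{\|q\|_{L^2}^2}{\sqrt3}\qquad\text{for }q\in L^2(\R).
\end{equation}

Let $D_R^2=\int w'p^2\,d\xi\ge D^2$. Split $p=p_1+p_2$, where $p_1$ is the restriction of $p$ to $|\xi|\le\sqrt R$. We have $|w|\lesssim\min(|\xi|,R)$ everywhere, and $|w-\xi|\lesssim R^{-1}|\xi|$ for $|\xi|\le\sqrt R$. Therefore
\begin{gather*}
\|p_1\|_{L^2}^2\le(1+R^{-1})D_R^2,\qquad \|\jp\xi^{-3/4}p_2\|_{L^2}\lesssim R^{-3/8}D_R,\\
\|\jp\xi^{-5/4}wp_2\|_{L^2}\lesssim R^{-1/8}D_R .
\end{gather*}
We apply \eqref{Kbound} to each term in
$$\int wp\,\mathcal Kp=\int\xi p_1\mathcal Kp_1+\int(w-\xi)p_1\mathcal Kp_1+\int wp_1\mathcal Kp_2+\int wp_2\mathcal Kp .$$
This gives $2\int wp\,\mathcal Kp\le(3^{-1/2}+CR^{-1/8})D_R^2$, which is at most $\frac34D_R^2$ for large $R$.
\end{proof}

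\subsection{Nonlinear stability}

\begin{proof}[Proof of Theorem \ref{stability}]
By \eqref{sym} we may assume $m\ge0$ and $a+m=1$. Then \eqref{small} gives
\begin{equation}\label{small2}
N(0)\lesssim\delta,\qquad |\varphi(0,\xi)|\lesssim\delta(1+a|\xi|).
\end{equation}
Suppose first that $\eta_\ini$ is admissible. On the lifespan of the solution define
$$J(t)=\exp\int_0^t(a+b)\,d\tau,\qquad I(t)=1+a\int_0^tJ\,d\tau,\qquad \mu=\frac JI .$$
Thus $\mu(0)=1$ and $\mu'/\mu=a+b-a\mu$. Let $\varepsilon\in(0,\frac12)$ be a small absolute constant, to be fixed in Step 1, and assume that
\begin{equation}\label{boot}
N(t)+|\mu(t)-1|\le\varepsilon\qquad\text{for }0\le t\le T .
\end{equation}
We will show that the left side is then $O(\delta)$, uniformly in $T$.

\emph{Step 1. The energy estimate.} Let $w$ be as in Lemma \ref{virial}. For a constant $K\ge1+\|w\|_{L^\infty}$ set
$$g(t,\xi)=\mu\big(K+w(\mu\xi)\big),\qquad \mathcal E=\int g\,p^2\,d\xi .$$
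Since $\partial_tg=\frac{\mu'}\mu\partial_\xi(\xi g)$, we have $\partial_tg+\partial_\xi(Ug)=\partial_\xi\big((-a\mu\xi-m+\psi)g\big)$. The coefficient $b$ has disappeared. By \eqref{line}, $\mathcal E'=aQ_1+mQ_2+Q_3$, where
\begin{align*}
Q_1&=-\mu\int\partial_\xi(\xi g)\,p^2+2\int\xi g\,p\,\partial_\xi r,\\
Q_2&=-\int\partial_\xi g\;p^2+2\int g\,p\,\partial_\xi r,\\
Q_3&=\int\partial_\xi(\psi g)\,p^2+2\int\varphi g\,p\,\partial_\xi r .
\end{align*}

Consider first the value $\mu=1$. The functions $w$ and $\xi w'$ are bounded. So Lemma \ref{key} and \eqref{w2} give
$$Q_1\le-\big((1-3^{-1/2})K-C\big)N^2,$$
with $C$ independent of $K$. Since $1-3^{-1/2}>\frac25$, we can fix $K$ so large that $Q_1\le-\frac25\mathcal E-N^2$. Lemmas \ref{key} and \ref{virial} give $Q_2\le-\frac14D^2$.

For general $\mu$, the function $g$ differs from its value at $\mu=1$ by $O(|\mu-1|)$, and $\partial_\xi g$ differs by $O(|\mu-1|\jp\xi^{-3/2})$. By \eqref{w2},
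$$\int\jp\xi|p\,\partial_\xi r|\lesssim N^2,\qquad \int\jp\xi^{1/2}|p\,\partial_\xi r|\lesssim D^2 .$$
Hence $Q_1$ and $\mathcal E$ change by $O(|\mu-1|N^2)$, and $Q_2$ changes by $O(|\mu-1|D^2)$. Moreover $|\partial_\xi(\psi g)|\lesssim D\jp\xi^{-3/4}$ by \eqref{w2}. Together with \eqref{w1} this gives
$$|Q_3|\lesssim D\int\jp\xi^{-3/4}p^2+N\int\jp\xi^{1/2}|p\,\partial_\xi r|\lesssim ND^2 .$$

Since $a+m=1$ and $D\le N$, we have $aN^2+\frac m4D^2\ge\frac14(aN^2+D^2)$. Altogether,
$$\mathcal E'\le-\tfrac25a\,\mathcal E-\big(\tfrac14-C\varepsilon\big)(aN^2+D^2).$$
Fix $\varepsilon$ with $C\varepsilon\le\frac18$. As $\mathcal E\simeq N^2$, we conclude that
\begin{equation}\label{energy}
N(t)\lesssim e^{-at/5}N(0)\lesssim\delta\quad(0\le t\le T),\qquad \int_0^TD^2\,dt\lesssim N(0)^2\lesssim\delta^2 .
\end{equation}

\emph{Step 2. The modulation parameter.} We claim that $|\mu(t)-1|\lesssim\delta$ on $[0,T]$. If $a\ge\frac12$, this follows from
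$$(\mu^{-1}-1)'=-a(\mu^{-1}-1)-b\mu^{-1},\qquad |b|\lesssim\delta .$$
So let $a<\frac12<m$ and fix $t\le T$. Let $X(\tau)$, $0\le\tau\le t$, be the particle that reaches $\xi=0$ at time $t$. That is, $X'=U(\tau,X)$ and $X(t)=0$. Put
$$\kappa(\tau)=\frac{J(\tau)}{J(t)},\qquad Y(\tau)=\kappa(\tau)X(\tau),\qquad Z(\tau)=\int_\tau^t\kappa\,ds .$$
We have $J=\mu I$ with $\frac12\le\mu\le2$ and $0\le I'/I=a\mu\le1$. Hence
\begin{equation}\label{kappa}
\kappa(\tau)\le4\kappa(s)\quad\text{for }\tau\le s\le t,\qquad \kappa(s)\ge\frac1{4e}\quad\text{for }t-1\le s\le t .
\end{equation}
In particular $\kappa\le4$. The formula for $U$ gives $(JX)'=J(\psi-m)$, so
$$Y(\tau)=mZ(\tau)-\int_\tau^t\kappa(s)\,\psi(s,X(s))\,ds .$$
Let $Y^*(\tau)=\sup_{[\tau,t]}\jp Y$. By \eqref{w2}, $|\psi(s,X(s))|\lesssim D\kappa^{-1/4}\jp Y^{1/4}$. By Cauchy-Schwarz and \eqref{energy},
$$|Y-mZ|\lesssim(Y^*)^{1/4}\int_\tau^tD\kappa^{3/4}ds\lesssim\delta\,(Y^*)^{1/4}Z^{1/2}.$$
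Since $Z$ is monotone, this implies $Y^*\lesssim1+Z$, and then
\begin{equation}\label{traj}
|Y(\tau)-mZ(\tau)|\lesssim\delta\big(1+Z(\tau)\big),\qquad0\le\tau\le t .
\end{equation}
For $\tau\le t-1$ we have $Z\gtrsim1$ by \eqref{kappa}. If $\delta$ is small, then $Y\ge Z/4$, and so $X(\tau)\ge(t-\tau)/16$ by \eqref{kappa} again. Thus \eqref{w2} and \eqref{energy} give
$$\int_0^t|r(\tau,X(\tau))|\,d\tau\lesssim\int_0^tD(\tau)\jp{t-\tau}^{-3/4}d\tau\lesssim\delta .$$

We now integrate the first equation in \eqref{line} along $X$. Since $\partial_\xi U=-(a+b)+r$, we get
\begin{equation}\label{transport}
m+\varphi(t,0)=e^{O(\delta)}\,\frac{aX(0)+m+\varphi(0,X(0))}{J(t)} .
\end{equation}
Here $X(0)=J(t)Y(0)$ and $aZ(0)=(I(t)-1)/J(t)\le2$. By \eqref{traj} and \eqref{small2},
$$\frac{aX(0)+m}{J(t)}=\frac m{\mu(t)}+O(\delta),\qquad \frac{|\varphi(0,X(0))|}{J(t)}\lesssim\delta\Big(\frac1{J(t)}+a|Y(0)|\Big)\lesssim\delta .$$
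Also $|\varphi(t,0)|\lesssim\delta$ by \eqref{w1}. So \eqref{transport} gives $m/\mu(t)=m+O(\delta)$, which proves the claim.

\emph{Step 3. Conclusion.} If $\delta$ is small, Steps 1 and 2 improve \eqref{boot}. By continuity, \eqref{energy} holds on the whole lifespan. By Lemma \ref{weighted} the $H^1$ norm stays bounded. So the solution is global and satisfies \eqref{decay}.

Now let $\eta_\ini$ be general. Multiply $\varphi(0,\xi)$ by a cutoff $\chi(\xi/n)$, mollify, and add a constant to restore the zero mean. This produces admissible data that satisfy \eqref{small2} uniformly in $n$. By Hardy's inequality they converge to $\eta_\ini$ in $\HD$. The corresponding solutions are bounded in $H^1$, and converge in $L^2$ to the local solution with datum $\eta_\ini$. By lower semicontinuity that solution obeys \eqref{decay}, and so it is global.

Finally, $\|\omega\|_{H^1}^2$ and $\langle\omega,\Omega\rangle_{H^1}$ are Lipschitz in time, because $\omega$ is bounded in $H^1$. Thus $\|\eta(t)\|_{H^1}^2$ is Lipschitz and integrable on $[0,\infty)$, and it tends to zero.
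\end{proof}

\begin{proof}[Proof of Corollary \ref{conj}]
We have $|m-\alpha|\lesssim\|\zeta_\ini\|_{\HD}$. So $\lambda=1+|m|\simeq1+|\alpha|$, and the mean zero function $\eta_\ini=\omega_\ini-\Omega_{1,m}$ satisfies
$$\|\eta_\ini\|_{\HD}\lesssim\|\zeta_\ini\|_{\HD}\lesssim\delta_1\sqrt\lambda .$$
By Cauchy-Schwarz, $|\eta_\ini(\theta)|\lesssim\delta_1\sqrt\lambda\,|\theta|^{3/2}\le\delta_1(\lambda\theta^2+|\theta|)$. Thus Theorem \ref{stability} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dichotomy}]
Data without zeros are covered by Proposition \ref{nozero}. In case (i) we may assume $\theta_0=0$, and by \eqref{sym} it suffices to consider $t\ge0$.

Let $\Pi F$ be the ground state that has the same mean as $F$, and the same value and slope at $0$. Then $\Pi$ is a bounded projection of $C^2$ onto $\G$, and $\Pi\omega_\ini=\Omega_{a,m}$. Hence $\lambda=a+|m|\simeq\|\Omega\|_{C^2}$, and $\eta_\ini=(1-\Pi)(\omega_\ini-\Omega)$ satisfies $\|\eta_\ini\|_{C^2}\lesssim\delta_0\lambda$. Since $\eta_\ini$ and its derivative vanish at $0$, \eqref{small} holds for small $\delta_0$. Theorem \ref{stability} gives convergence in $H^1$, at an exponential rate if $a>0$.

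By interpolation it remains to bound $\eta$ in $H^{3/2}$. Approximating in $C^2$, we may assume that $\eta$ is admissible. We use the quadratic form of \cite{JSS},
$$\mathcal X^2=\sum_{k\ge1}n_k|\eta_k|^2,\qquad n_k=(k-1)^2(k+1).$$
Since $n_k\eta_k=(k^3-k)\zeta_k$, formula \eqref{fourierL} shows that $\Re\sum n_k\overline{\eta_k}(L\eta)_k=0$ for all $a$ and $m$. The quadratic term in \eqref{pert} has Fourier coefficients $-i\sum_{j+l=k}\frac{j-l}{|j|}\eta_j\eta_l$, up to a rotation term coming from the mean of $v$, which does not affect $\mathcal X$. Collecting terms, and writing $k=j+l$, we obtain
$$\frac d{dt}\mathcal X^2=\Re\sum_{j,l\ge1}\frac{i\sigma(j,l)}{jlk}\,\eta_j\eta_l\overline{\eta_k},\qquad \sigma=n_kk(j-l)^2-n_jj^2(k+l)-n_ll^2(k+j).$$
The polynomial $\sigma$ has degree six and is divisible by $jl$. Its part of degree six is $-j^2l^2(j^2+4jl+l^2)$. Hence $|\sigma|\lesssim j^2l^2k^2+jlk^3\lesssim(jlk)^2$.

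Let $y=\sum_{k\ge1}k|\eta_k|e^{ik\theta}$. By the embedding $H^{1/6}\subset L^3$ and interpolation,
$$\Big|\frac d{dt}\mathcal X^2\Big|\lesssim\|y\|_{L^3}^3\lesssim\|y\|_{L^2}^2\|y\|_{H^{1/2}}\lesssim\|\eta\|_{H^1}^2\big(\mathcal X+\|\eta\|_{H^1}\big).$$
By \eqref{decay}, $\|\eta\|_{H^1}$ is bounded and square integrable in time. So $\mathcal X$ is bounded, and so is $\|\eta\|_{H^{3/2}}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{growth}]
Take $\theta_0=0$. Then $a=0$ and $\omega_\infty=m(1-\cos\theta)$. The function $\sqrt{\omega_\ini}$ lies in $H_0^1(0,2\pi)$ and is not a multiple of $\sin\frac\theta2$. Hence Wirtinger's inequality is strict, and
\begin{equation}\label{wirt}
\int(\partial_\theta\sqrt{\omega_\ini})^2>\frac14\int\omega_\ini=\frac14\int\omega_\infty=\int(\partial_\theta\sqrt{\omega_\infty})^2 .
\end{equation}
Suppose that $\|\partial_\theta^2\omega(t_n)\|_{L^\infty}\le B$ along a sequence $t_n\to\infty$. Then $\omega(t_n)\to\omega_\infty$ in $C^1$. Since $\omega\ge0$, Taylor's formula gives $|\partial_\theta\omega(t_n)|^2\le2B\omega(t_n)$. By dominated convergence, $\partial_\theta\sqrt{\omega(t_n)}\to\partial_\theta\sqrt{\omega_\infty}$ in $L^2$. This contradicts \eqref{wirt}, because $\|\partial_\theta\sqrt{\omega(t)}\|_{L^2}$ is conserved \cite[Theorem 1.1]{LLR}.
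\end{proof}

\section{Invariance of the Gaussian Free Field}

We use the compactness method of Albeverio and Cruzeiro \cite{AC}, see also \cite{BTT}. In general that method gives only stationary weak solutions. Here Lemma \ref{unique} turns them into a flow.

\begin{proof}[Proof of Theorem \ref{gibbs}]
Write \eqref{eqf} as $\partial_tf=\mathcal B(f)$, where $\mathcal B(f)=-\partial_\theta(uf)+\frac32f\partial_\theta u$. Let $\pi_n$ be the projection onto the frequencies $|k|\le n$. We consider the ODE
\begin{equation}\label{galerkin}
\partial_tf=\pi_n\mathcal B(f),\qquad f=\pi_nf .
\end{equation}

\emph{Step 1. The truncated flow preserves the law of $\pi_nf$ under $\rho$.} For smooth $f$ and $\omega=|f|^2$, integration by parts as in \cite{LLR} gives
$$\int f\cdot\mathcal B(f)=\int\omega H\omega=0,\qquad \int\partial_\theta f\cdot\partial_\theta\mathcal B(f)=\frac14\int\partial_\theta\omega\,H\partial_\theta\omega=0 .$$
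So \eqref{galerkin} conserves $\|f\|_{H^1}$. It remains to check that its vector field is divergence free.

Perturb the component $f_j$ in the direction of an element $e$ of the real orthonormal Fourier basis. The velocity changes by $\dot u=-2\Lambda^{-1}(f_je)$, where $\Lambda^{-1}$ annihilates constants. The corresponding diagonal entry of the differential is
$$\int e\Big(-u\partial_\theta e+\frac12e\,\partial_\theta u-\dot u\,\partial_\theta f_j+\frac12f_j\partial_\theta\dot u\Big)=\int e^2\partial_\theta u-2\int f_j\partial_\theta e\;\Lambda^{-1}(f_je).$$
Here we used that $\int f_je\,\partial_\theta\dot u=2\int f_je\,H(f_je)=0$. The entry vanishes if $e$ is constant. Now add the entries for $\cos k\theta$ and $\sin k\theta$. The first terms cancel because $\cos^2+\sin^2=1$, and the second terms cancel because $\Lambda^{-1}$ is symmetric. So the divergence is zero, and Liouville's theorem gives the invariance.

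\emph{Step 2. Tightness.} Let $f^n$ be the resulting stationary solution of \eqref{galerkin}. For $\gamma'<\frac12$, all moments of $\|f^n(t)\|_{C^{\gamma'}}$ are bounded uniformly in $n$ and $t$, by the usual estimates for Gaussian Fourier series. Since $\|\mathcal B(f)\|_{H^{-1}}\lesssim\|f\|_{L^\infty}^3$, stationarity gives
$$\mathbb E\|f^n(t)-f^n(s)\|_{H^{-1}}^q\le C_q|t-s|^q\qquad\text{for all }1\le q<\infty .$$
For $0<\gamma<\gamma'$ we interpolate between $H^{-1}$ and $C^{\gamma'}$. This yields
$$\mathbb E\|f^n(t)-f^n(s)\|_{C^\gamma}^q\le C|t-s|^{\vartheta q},\qquad \vartheta=\frac{\gamma'-\gamma}{\gamma'+3/2},$$
with $C$ independent of $n$. We apply Kolmogorov's criterion and the compactness of embeddings between H\"older spaces. It follows that the laws $\mathbb Q_n$ of $f^n$ are tight in the Polish space $C(\R;\mathcal C)$, and that all moments of $\sup_{0\le t\le1}\|f^n(t)\|_{C^\gamma}$ are bounded uniformly in $n$. Let $\mathbb Q$ be a limit point. It is stationary, it obeys the same moment bounds, and its marginal at each time is $\rho$.

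\emph{Step 3. The flow.} For a trigonometric polynomial $e$ and a rational $t$, consider the identity
$$\int\big(f(t)-f(0)\big)e\,d\theta=\int_0^t\!\!\int\Big(u\,\partial_\theta e+\frac32e\,\partial_\theta u\Big)f\,d\theta\,ds .$$
It defines a closed subset of $C(\R;\mathcal C)$, which has full $\mathbb Q_n$-measure for large $n$. Hence $\mathbb Q$ is concentrated on the closed set of global solutions of \eqref{eqf}.

On this set the continuous map $f\mapsto f(0)$ is injective, by Lemma \ref{unique}. By the Lusin-Souslin theorem its image $\Sigma\subset\mathcal C$ is Borel, and so is its inverse. Thus $\rho(\Sigma)=1$, and \eqref{eqf} defines a group of Borel bijections of $\Sigma$ that preserve $\rho$.

The growth bound follows from the moment bounds, stationarity and the Borel-Cantelli lemma. The recurrence follows from Poincar\'e's theorem, applied to the time-one map and a countable base of $\mathcal C$. Finally, $\G$ is closed in the space of distributions. Almost surely $|f_\ini|^2\notin\G$, since its second Fourier coefficient is a non-zero quadratic form in the Gaussians $g_k$. This gives the last assertion.
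\end{proof}

\section{Appendix}

We prove the uniqueness statement used in Section 4.

\begin{lem}\label{unique}
Let $0<\gamma<1$. Two distributional solutions $f_1,f_2\in C([-T,T];C^\gamma)$ of \eqref{eqf} that agree at $t=0$ are equal.
\end{lem}

\begin{proof}
The velocities $u_i$ lie in $C([-T,T];C^{1,\gamma})$. For a given Lipschitz velocity, the linear transport equation in \eqref{eqf} has a unique bounded solution, and it is given by characteristics \cite{DL}. So it suffices to show that $u_1=u_2$. The characteristic formula also shows that $\omega_i=|f_i|^2$ solves
$$\partial_t\omega_i+\partial_\theta(u_i\omega_i)=2\omega_iH\omega_i .$$
In particular $\omega_1$ and $\omega_2$ have the same mean.

Let $v=u_1-u_2$, so that $\omega_1-\omega_2=-\partial_\theta Hv$. We test the difference of the two equations against $\Lambda^{-1}v$, and use $\partial_\theta\Lambda^{-1}=-H$. This gives
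$$\frac12\frac d{dt}\|v\|_{L^2}^2=\frac12\int\partial_\theta u_1\,(Hv)^2+\int\omega_2\,v\,Hv-\int\mathcal R\,\Lambda^{-1}v,$$
where $\mathcal R=2(\omega_1H\omega_1-\omega_2H\omega_2)$. The first two terms are $O(\|v\|_{L^2}^2)$.

The functions $F_i=\omega_i+iH\omega_i$ extend to bounded holomorphic functions on the unit disc, and $\mathcal R=\Im\big((F_1+F_2)(F_1-F_2)\big)$. For holomorphic $F$, Parseval's identity gives
$$\|F\|_{H^{-1}(\So)}^2\simeq\int_{|z|<1}|F(z)|^2(1-|z|)\,dA(z).$$
Therefore $\|\mathcal R\|_{H^{-1}}\lesssim\|F_1+F_2\|_{L^\infty}\|F_1-F_2\|_{H^{-1}}\le C\|v\|_{L^2}$. We conclude that $|\frac d{dt}\|v\|_{L^2}^2|\le C\|v\|_{L^2}^2$, and $v=0$ by Gronwall's inequality.
\end{proof}

\end{document}
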